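\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{remark}{\sc Remark}

\def\R{{\mathbb R}}
\def\cH{{\mathcal H}}
\def\cR{{\mathcal R}}
\def\cV{{\mathcal V}}
\def\cC{{\mathcal C}}
\def\fm{{\mathfrak m}}
\def\fl{{\mathfrak l}}
\def\tL{{\tilde L}}
\def\loc{{\rm loc}}
\def\ep{\varepsilon}
\def\div{\operatorname{div}}
\def\arccosh{\operatorname{arccosh}}

\title[Change of topology for the free-surface Euler equations]
{Coalescence, splitting and loss of uniqueness for the free-surface
incompressible Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
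We prove that solutions of the 3D free-surface incompressible Euler equations
with surface tension can be continued through a change of topology, and that
the continuation is not unique. Suppose that two parts of a smooth, centrally
symmetric potential flow touch at a point, and that the gap between them
vanishes to sufficiently high order in time. Then, besides the flow in which
they move apart, there is a continuum of flows in which they are joined by a
neck. All of these flows conserve energy and are classical solutions outside a
single point of space-time. Such contacts are dense among the symmetric
contacts with zero impact speed. Reversing time, we obtain drops which split
into two smooth drops that then move apart.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and its background}
Consider a perfect liquid of unit density, surrounded by vacuum, which occupies
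a bounded open set $\Omega(t)\subset\R^3$ with boundary $\Gamma(t)$. Its
velocity $\mathbf u$ and pressure $p$ satisfy
\begin{subequations}\label{euler}
\begin{alignat}{2}
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla p&=0
   &&\text{in }\Omega(t),\\
\div\mathbf u&=0&&\text{in }\Omega(t),\\
p&=\sigma H\qquad&&\text{on }\Gamma(t),\\
V&=\mathbf u\cdot n&&\text{on }\Gamma(t).
\end{alignat}
\end{subequations}
Here $n$ is the exterior unit normal, $V$ is the normal speed of $\Gamma(t)$,
$H$ is the sum of the principal curvatures, and $\sigma>0$ is the surface
tension.

Local well-posedness was proved by Beyer \& G\"unther \cite{BG} for potential
flows, and by Coutand \& Shkoller \cite{CS07} and Shatah \& Zeng \cite{SZ} for
general flows. In this theory $\Omega(t)$ is a diffeomorphic image of
$\Omega(0)$. Real drops, however, merge and break up. It is a basic question
whether (\ref{euler}) can describe these events, and whether it determines what
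happens after them.

Several ways of reaching a singularity are known. Castro, C\'ordoba, Fefferman,
Gancedo \& G\'omez-Serrano \cite{CCFGG13,CCFGG12} and Coutand \& Shkoller
\cite{CS14} constructed {\it splash} singularities, at which a smooth free
surface touches itself. The continuation provided by the local theory ignores
the contact: the two parts of the liquid do not interact, and may overlap. For
planar interfaces between two fluids, a smooth splash is impossible
\cite{FIL,CS16}. Luo \& Yang \cite{LY1,LY2} study the collapse of a cavity.
The work closest to ours is that of Carballeira, Castro-L\'opez,
Garc\'ia-Ju\'arez, G\'omez-Serrano \& Pasquariello \cite{CCGGP}, who construct
planar self-similar solutions of the type proposed by Keller \& Miksis
\cite{KM}. Two of their unbounded wedges can touch at one instant, but they are
disjoint both before and after it. For the passage from one topology to
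another we know only of formal and numerical studies, such as
\cite{DHL,DEJ,Eg}.

We construct solutions of (\ref{euler}) which make this passage, and we show
that smooth initial data do not determine whether it takes place.

\subsection{Main results}
All of our solutions are potential flows, $\mathbf u=\nabla\Phi$.

\begin{definition}[Contact states]\label{contact}
A contact state consists of a smooth compact $3$-manifold with boundary,
immersed in $\R^3$ and not necessarily connected, together with a harmonic
function on it which is smooth up to the boundary, such that
\begin{itemize}
\item[(a)] the immersion is injective, except that two boundary points are
mapped to the origin;
\item[(b)] the domain and the potential are invariant under $x\mapsto-x$;
\item[(c)] at the origin, the two sheets of the boundary have positive
principal curvatures.
\end{itemize}
Let $(\bar\Omega(t),\bar\Phi(t))$, $|t|\le t_0$, be the smooth immersed solution
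which equals this state at $t=0$. Let $d(t)$ be the signed distance from the
origin to either sheet, counted positive on the vacuum side. The contact has
order $m$ if
$$d(t)=a\,t^m+O(t^{m+1})\quad\text{with }a>0.$$
\end{definition}

If $m$ is even, then $\bar\Omega(t)$ is embedded for small $t\ne0$, so that the
two sheets graze at $t=0$.

\begin{theorem}[Coalescence]\label{theorem1}
For each integer $s\ge3$ there is an integer $m_0$, depending only on $s$, with
the following property. For every contact state of order $m\ge m_0$ there exist
$T>0$ and potential flows $(\Omega_\beta(t),\Phi_\beta(t))$, $-1<\beta<1$, which
solve (\ref{euler}) for $0<t\le T$, and such that
\begin{itemize}
\item[(i)] the free surface is embedded, the surface and the potential are of
class $C^s$ in space and time, and $\Omega_\beta(t)$ is diffeomorphic to
$\bar\Omega(t)$ with the two sheets joined by a solid neck;
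\item[(ii)] as $t\downarrow0$, the functions $1_{\Omega_\beta}$ and
$1_{\Omega_\beta}\nabla\Phi_\beta$ converge in $L^2(\R^3)$ to those of the
contact state, and the surface area converges as well; outside any neighborhood
of the origin, the difference from $(\bar\Omega,\bar\Phi)$ tends to zero with
its space-time derivatives of order at most $s$;
\item[(iii)] as $t\downarrow0$, the surface $\ell(t)^{-1}\Gamma_\beta(t)$
converges in $C^s_\loc$ to a catenoid of waist radius one, where
$$\ell(t)=(1+o(1))\,\frac{a\,t^m}{(m-\frac23)|\log t|}\,;$$
\item[(iv)] different values of $\beta$ give different states of the fluid at
every $t\in(0,T]$.
\end{itemize}
\end{theorem}

The hypothesis places no restriction on the global shape or the genus of the
liquid.

\begin{theorem}[Density of contacts of high order]\label{theorem2}
Let $m\ge2$. Every contact state with $d'(0)=0$ is a limit of contact states of
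order $m$, in the sense that the boundaries and the boundary values of the
potentials converge in $C^2$.
\end{theorem}

We call $(\Omega(t),\mathbf u)$ a {\it weak solution} if $\div\mathbf u=0$ in
$\Omega(t)$ and
\begin{equation}\label{weak}
\begin{gathered}
\int\!\!\int_{\Omega(t)}(\partial_t\xi+\mathbf u\cdot\nabla\xi)\,dx\,dt=0,\\
\int\!\!\int_{\Omega(t)}(\mathbf u\cdot\partial_t\boldsymbol\xi
+\mathbf u\otimes\mathbf u:\nabla\boldsymbol\xi)\,dx\,dt
=\sigma\int\!\!\int_{\Gamma(t)}\div_\Gamma\boldsymbol\xi\,dS\,dt
\end{gathered}
\end{equation}
for all test functions $\xi$ and all divergence-free test fields
$\boldsymbol\xi$. Its energy is
$\frac12\int_{\Omega(t)}|\mathbf u|^2+\sigma|\Gamma(t)|$.

\begin{corollary}[Change of topology and loss of uniqueness]\label{cor}
Let $s\ge3$.
\begin{itemize}
\item[(a)] There are $C^\infty$ initial data, consisting of two disjoint
strictly convex drops, which launch a continuum of weak solutions. Each of them
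is irrotational, has constant energy, and is a classical solution of class
$C^s$ outside one point of space-time. In one of them the drops touch and
separate. In all of the others they merge into a single drop.
\item[(b)] There are weak solutions with the same properties in which one drop,
diffeomorphic to a ball, splits into two strictly convex $C^\infty$ drops which
then move apart.
\end{itemize}
\end{corollary}

\begin{remark}
This loss of uniqueness has a different origin from the one produced by convex
integration \cite{DS}. There is no vorticity, and (\ref{euler}) holds pointwise
except at one point. It is closer to the loss of uniqueness for mean curvature
flow after a singularity \cite{AIC}.
\end{remark}

\begin{remark}
We do not treat a splash with nonzero impact speed. The central symmetry and
the absence of vorticity are both used in the proof. The merged solutions have
finite, though arbitrarily high, regularity, and we do not compute $m_0$.
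\end{remark}

\subsection{Variational form of the Euler equations}
Rescaling time, we set $\sigma=1$. For potential flows, (\ref{euler}) becomes
\begin{equation}\label{potential}
\Delta\Phi=0\ \text{ in }\Omega(t),\qquad
V=\partial_n\Phi,\quad\partial_t\Phi+\tfrac12|\nabla\Phi|^2+H=c(t)\
\text{ on }\Gamma(t).
\end{equation}
The function $c(t)$ can be prescribed freely, by adding a function of time to
$\Phi$. By Luke's principle \cite{Lu}, these are the Euler--Lagrange equations
of the action
\begin{equation}\label{action}
\int\Big(\int_{\Gamma(t)}\Phi V\,dS-\frac12\int_{\Omega(t)}|\nabla\Phi|^2dx
-|\Gamma(t)|+c(t)|\Omega(t)|\Big)dt .
\end{equation}

We use the local theory in the following form; see \cite{BG,CS07,SZ}, and
\cite{JL} for the persistence of smoothness.

\begin{proposition}\label{lwp}
Smooth embedded data generate a smooth solution of (\ref{euler}), forward and
backward in time, which depends continuously on the data. The solution can be
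continued as long as $\Gamma(t)$ remains in a compact set of embedded $C^2$
surfaces and $\Gamma(t)$, $\mathbf u(t)$ remain bounded in $H^7$. Solutions of
class $H^7$ are unique.
\end{proposition}

In Lagrangian variables the proof of local existence uses only the local
injectivity of the flow map. It therefore applies to immersed domains, as in
\cite{CS14}, and this gives the solution $(\bar\Omega,\bar\Phi)$ of Definition
\ref{contact}. For two separate drops, as in Corollary \ref{cor}, this
observation is not needed.

\subsection{Methodology and outline}

\subsubsection{The neck}
In time $t$, surface tension acts over a distance $t^{2/3}$. On smaller scales
we expect the surface to be nearly minimal. We therefore join the two sheets by
the catenoid which reaches the height $d(t)$ at the distance $t^{2/3}$ from its
axis. Catenoidal necks are familiar from the gluing of surfaces of constant
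mean curvature \cite{Ka}. The idea of placing a concentrating profile on a
smooth solution which vanishes to high order is due to Bourgain \& Wang
\cite{BW}, in the setting of the nonlinear Schr\"odinger equation.

\subsubsection{Artificial viscosity and a smoothed problem}
The energy estimate near the neck loses a large power of its radius $\ell$,
while the glued flow is accurate only to logarithmic order. We need a much
better approximation, and we obtain it without any asymptotic expansion. We add
an artificial viscosity which acts on the time scale $\ell$. This scale is long
compared with the capillary time $\ell^{3/2}$ of the neck, so that the neck
responds statically and carries a negligible part of the energy of the
perturbation. The loss then disappears. A filtered copy of the viscous term is
subtracted, which makes the smoothed problem consistent with (\ref{euler}) to
high order. As in \cite{CS07}, we estimate time derivatives first and recover
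space derivatives from elliptic estimates.

\subsubsection{Exact solutions}
We then solve (\ref{euler}) from an initial time $\tau$ and let $\tau\to0$, as
in Merle \cite{Me}. The catenoid has one unstable mode (compare \cite{DKSW}),
which we control by a shooting argument of the kind used in \cite{CMM}. The
final amplitude of this mode remains free. It is the parameter $\beta$.

\vspace{.1in}\noindent{\bf Outline.}
Sections \ref{sec_ref}--\ref{sec_linear} describe the glued flow and the
linearized operator. Sections \ref{sec_smooth} and \ref{sec_apriori} treat the
smoothed problem. Theorem \ref{theorem1} is proved in Sections
\ref{sec_mode}--\ref{sec_limit}. Theorem \ref{theorem2} and Corollary \ref{cor}
are proved in Section \ref{sec_density}.

\subsection{Notation}
We fix a smooth function $0\le\chi\le1$, equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. The integer $K\ge6$ will be chosen in Section
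\ref{sec_exact} in terms of $s$ alone, and $m_0=4K$. Until Section
\ref{sec_density} we fix a contact state of order $m\ge4K$.

The time $t$ lies in $(0,T]$, and $T$ is always chosen last. Constants $c$, $C$
and those implicit in $\lesssim$ may depend on $K$ and on the contact state,
hence on $m$. A constant is {\it universal} if it depends on none of these. We
write $o(1)$ for a quantity which tends to zero with $t$, uniformly in space
and in the initial time $\tau$. For a time-dependent unknown $u$ we write
$u_k=\partial_t^ku$.

\section{The glued reference flow}\label{sec_ref}

Choose orthonormal coordinates $x=(y,z)\in\R^2\times\R$, depending smoothly on
$t$, such that near the origin one sheet of $\partial\bar\Omega(t)$ is a graph
$z=f(t,y)$ with the liquid above it, and
$$c|y|^2\le f(t,y)-d(t)\le C|y|^2 .$$
Extend $\bar\Phi$ smoothly from this part of the liquid to a neighborhood of
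the origin. After subtracting a function of time, the extension vanishes at
$x=0$. This fixes the function $c(t)$ in (\ref{potential}).

Let $\rho=t^{2/3}$, and define $\ell(t)<\rho/2$ by $\ell\log(2\rho/\ell)=d(t)$.
Then $\ell$ has the asymptotic behavior stated in Theorem \ref{theorem1}, and
\begin{equation}\label{ell}
t\,\ell'/\ell=m+o(1),\qquad |(t\partial_t)^k\ell|\lesssim\ell .
\end{equation}
For $|y|\ge\ell$ we set
\begin{equation}\label{f0}
f^0=\chi\Big(\frac{|y|}\rho\Big)\ell\arccosh\frac{|y|}\ell
+\Big(1-\chi\Big(\frac{|y|}\rho\Big)\Big)d
+\Big(1-\chi\Big(\frac{|y|}{2\ell}\Big)\Big)(f-d).
\end{equation}
Near the origin and for $z\ge0$, the reference domain and potential are
$$\Omega^0(t)=\{|y|<\ell\}\cup\{z>f^0\},\qquad
\varphi^0=\big(1-\chi(|x|/2\ell)\big)\bar\Phi .$$
We extend them to $z\le0$ by the symmetry $x\mapsto-x$, and let them equal
$\bar\Omega(t)$ and $\bar\Phi$ elsewhere. The boundary $\Gamma^0(t)$ is smooth
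and embedded, and it is an exact catenoid for $|y|\le2\ell$. From now on $n$,
$A$, $H^0=\operatorname{tr}A$ and $V^0$ denote its normal, Weingarten map, mean
curvature and normal speed, and $\psi^0$ is the trace of $\varphi^0$.

The local length scale is
$$r=\big(\varrho(|x|)^2+\ell^2\big)^{1/2},$$
where $\varrho$ is smooth, equals the identity on $[0,r_0]$, and takes values
in $[r_0,2r_0]$ beyond $r_0$. The small number $r_0$ depends on the contact
state and will be fixed in Lemma \ref{coercive}. For a universal $c_*>0$, the
points
$$x=x'-\varsigma c_*r(x')n(x'),\qquad x'\in\Gamma^0,\quad0\le\varsigma\le4,$$
form a collar of $\Gamma^0$ in $\Omega^0$. For a function $g$ on $\Gamma^0$, we
define the vector field $Eg=\chi(\varsigma)g(x')n(x')$.

We let the points $x'$ move with velocity $V^0n$. We identify the domains
$\Omega^0(t)$ by the flow of the vector field which equals $\chi(\varsigma/2)$
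times the velocity of the point with fixed coordinates $(x',\varsigma)$. This
flow preserves the collar coordinates on the support of $Eg$. Unless stated
otherwise, $\partial_t$ now denotes the derivative along this flow.

For a positive weight $b$, we write $g\in S(b)$ if
$|(t\partial_t)^k(r\nabla)^jg|\le C_{jk}\,b$ for all $j,k$. It follows from
(\ref{ell}) and (\ref{f0}) that
\begin{equation}\label{symbols}
rA\in S(\ell/r+r),\qquad V^0\in S\big(t^{-1}\ell\log(2r/\ell)+r\big),\qquad
\varphi^0\in S(r).
\end{equation}
We introduce the weight
$$\fm=(\ell/r)^{1/2}+t .$$
The velocity of our flow belongs to $S(r\fm/t)$, and $(\bar\Omega,\bar\Phi)$ is
smooth up to $t=0$. Hence
\begin{equation}\label{slowly}
t\partial_tg\in S(\fm)\quad\text{when $g$ is the metric, }\ \log r,\ \ rA,\ \
r^{-1}\varphi^0\ \text{ or }\ V^0 .
\end{equation}
Thus the geometry changes at the rate $1/t$ only at the neck.

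\section{The Euler equations relative to the reference flow}\label{sec_ham}

\subsection{Canonical coordinates}
A perturbation is a pair $u=(\eta,\varphi)$ of even functions, with $\eta$
defined on $\Gamma^0$ and $\varphi$ on $\Omega^0$. We write $\psi$ for the trace
of $\varphi$. Define the normal displacement $\hat\eta$ by
$\eta=\int_0^{\hat\eta}\det(I+\theta A)\,d\theta$, and set
$$\Psi=\operatorname{Id}+E\hat\eta,\qquad\Omega=\Psi(\Omega^0),\qquad
\Phi\circ\Psi=\varphi^0+\varphi .$$
The map $\Psi$ is an immersion if $|\eta|/r+|\nabla\eta|$ is small.

Since $\eta\,dS$ is the displaced volume, we differentiate $\eta$ as a density:
$\eta_t$ is defined by $\eta_t\,dS=\partial_t(\eta\,dS)$. The antisymmetric form
$$\omega(u,u')=\int_{\Gamma^0}(\eta\psi'-\psi\eta')\,dS$$
is then independent of time. The pull-back of $V\,dS$ is $(\eta_t+\cV)\,dS$,
where $\cV=\cV(t,x,\eta,\nabla\eta)$. Up to a total derivative and terms
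independent of $u$, the integrand of (\ref{action}) is
$\int\psi\eta_t-\cH(t,u)$, with
$$\cH(t,u)=\frac12\int_\Omega|\nabla\Phi|^2+|\Gamma|
-\int_{\Gamma^0}(\psi^0+\psi)\cV+\int_{\Gamma^0}(\psi^0_t-c(t))\eta .$$
Therefore (\ref{potential}) is equivalent to
\begin{equation}\label{ham}
\omega(u_t,\cdot)=\cH'(u).
\end{equation}
Primes on $\cH$ denote derivatives with respect to $u$.

\begin{remark}\label{cauchy}
Testing (\ref{ham}) with pairs $(0,\varphi')$ of zero trace gives
$\Delta\Phi=0$, so that $\varphi$ is determined by $(\eta,\psi)$. What remains
is an evolution equation $\partial_t(\eta,\psi)=\mathfrak X(t,\eta,\psi)$. For
$n\ge3$, the maps $(\eta,\psi)\mapsto\nabla\varphi$ and $\mathfrak X$ are smooth
from $H^{n+2}\times H^{n+2}$ into $H^{n+1}$ and $H^n\times H^n$, respectively.
This follows from the Lax--Milgram lemma in the Dirichlet norm and from local
elliptic estimates, and neither of these involves the diameter of the domain.
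For our reference flow, each derivative of these maps is bounded by
$C\ell^{-p}$, where $p$ depends only on $n$ and on the order of the derivative.
\end{remark}

\subsection{Function spaces}
Let $X$ be the space of even pairs $v=(\eta,\varphi)$ with the norm
$$\|v\|^2=\int_{\Omega^0}|\nabla\varphi|^2
+\int_{\Gamma^0}\big(\psi^2+|\nabla\eta|^2+\eta^2+\ell^2r^{-4}\eta^2\big),$$
and let $\|\cdot\|_*$ be the dual norm. We collect the scale-invariant
quantities associated with $v$ in a vector $Dv$. On $\Gamma^0$,
$$Dv=(\eta/r,\ \nabla\eta,\ r^{-1/2}\psi).$$
In $\Omega^0$, $Dv$ consists of $r^{-1/2}\varphi$ and $r^{1/2}\nabla\varphi$,
together with, in the collar, the values of $\eta/r$ and $\nabla\eta$ at $x'$.
We integrate against the measure $d\mu=dS+r^{-1}dx$.

Near the origin, each half of $\Omega^0$ is uniformly bi-Lipschitz to a
half-space, and each half of $\Gamma^0$ to a plane with a disc of radius $\ell$
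removed. The Sobolev, trace and Hardy inequalities give
\begin{equation}\label{sobolev}
\|\psi\|_{L^4}+\|\eta\|_{L^{10}}+\|\varphi/r\|_{L^2(\Omega^0)}
+\|r^{-1/2}\psi\|_{L^2}\lesssim\|v\| .
\end{equation}
The averages of $\eta$ over consecutive dyadic annuli differ by at most a
multiple of the local Dirichlet norm. Summing these differences, we find that
\begin{equation}\label{annulus}
\int_{a\le r\le2a}|Dv|^2d\mu\lesssim\log(2a/\ell)\,\|v\|^2\quad(a\ge\ell),\qquad
\int|Dv|^2d\mu\lesssim|\log\ell|^2\|v\|^2 .
\end{equation}
The size of $v$ at the neck is measured by
$\|v\|_\loc^2=\int\fm|Dv|^2d\mu$. By (\ref{annulus}), for $a\ge1$,
\begin{equation}\label{tail}
\|v\|_\loc\lesssim\|v\|,\qquad
\int_{r\ge a\ell}\fm|Dv|^2d\mu\lesssim\big(a^{-1/4}+o(1)\big)\|v\|^2 .
\end{equation}
Finally, $\|\cdot\|_\flat$ denotes the norm of a functional on the subspace of
those $v\in X$ which are supported in $\{r\le\ell^{3/4}\}$. Since
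$|\omega(Y,v)|\lesssim\int r^{3/2}|DY||Dv|\,d\mu$, (\ref{annulus}) shows that
\begin{equation}\label{flat}
\|\omega(Y,\cdot)\|_\flat\le o(\ell)\,\|Y\| .
\end{equation}

\subsection{Structure of the Hamiltonian}

\begin{lemma}\label{structure}
Let $|Du|$ be small. For $p\ge2$ and $j\ge0$,
$$\partial_t^j\cH^{(p)}(u)[v^1,\dots,v^p]
=\int F_{jp}(t,x,Du)[Dv^1,\dots,Dv^p]\,d\mu ,$$
where $\partial_t$ acts at fixed $u,v^1,\dots,v^p$. We have $F_{0p}\in S(1)$ and
$t^jF_{jp}\in S(\fm)$ for $j\ge1$, and the same holds for all derivatives in
$Du$. Moreover,
\begin{equation}\label{hessian}
\cH''(0)[v,v]=\int_{\Omega^0}|\nabla\varphi|^2
+\int_{\Gamma^0}\big(|\nabla\eta|^2-|A|^2\eta^2\big)+B[v,v].
\end{equation}
The coefficients of $B$ lie in $S(r^{1/2})$, and those of $t\partial_tB$ in
$S(r^{1/2}\fm)$. The interior part of $B$ contains $\varphi$ only through
$\nabla\varphi$. The part of $B$ which is quadratic in the gradients is bounded
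by $Cr_0^{1/2}\|v\|^2$, with $C$ independent of $r_0$.
\end{lemma}

\begin{proof}
The ratio $\hat\eta/r$ is a smooth function of $\eta/r$ and $rA$. Hence
$\nabla\Psi$ and the area element of $\Gamma$ are smooth functions of
$(\eta/r,\nabla\eta)$ and of the scaled geometry. The kinetic energy is
$$\frac12\int_{\Omega^0}\big|\nabla\Psi^{-T}r^{1/2}\nabla(\varphi^0+\varphi)\big|^2
\det\nabla\Psi\,d\mu .$$
Since $\partial_tn=-\nabla V^0$ and $\partial_tA=-\nabla^2V^0-V^0A^2$, the
function $\cV$ is linear in $(V^0,r\nabla V^0,r^2\nabla^2V^0)$ and affine in
$\nabla\eta$. Its coefficients are smooth functions of $\eta/r$ and of the
scaled geometry. The bounds on $F_{jp}$ now follow from (\ref{symbols}) and
(\ref{slowly}).

In the volume coordinate $\eta$, the second variation of the area is the
surface integral in (\ref{hessian}). Each term of $B$ contains one of the
factors $r^{1/2}\nabla\varphi^0$, $r^{1/2}(r\nabla)^jV^0$ or
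$\psi^0(r\nabla)^jV^0$. The terms which are quadratic in the gradients all come
from the kinetic energy, and their coefficients are
$O(r^{1/2}|\nabla\varphi^0|+r|\nabla\varphi^0|^2)$.
\end{proof}

\subsection{The error of the reference flow}
We say that a functional has {\it density} $g$ if it is given by
$v\mapsto\int g\cdot Dv\,d\mu$.

\begin{lemma}\label{residual}
We can write $\cH'(0)=\omega(R,\cdot)+\cR$, where $t\,DR$ and the density of
$\cR$ are supported in $\{r\le C\rho\}$ and belong to
$S(\ell(r\rho)^{-1/2})$. For every $k$,
\begin{equation}\label{resnorm}
t\|R_k\|+\|\cR_k\|_*\lesssim\ell t^{-k},\qquad\|\cR_k\|_\flat=o(\ell t^{-k}).
\end{equation}
\end{lemma}

\begin{proof}
The Eulerian variation of the potential in the direction $v$ is
$\varphi-E\eta\cdot\nabla\varphi^0$. The first variation of (\ref{action})
therefore gives
$$\cH'(0)[v]=\int_{\Gamma^0}(g_1\psi+g_2\eta)
-\int_{\Omega^0}\Delta\varphi^0\,(\varphi-E\eta\cdot\nabla\varphi^0),$$
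where, with $\partial_t$ taken at fixed $x$,
$$g_1=\partial_n\varphi^0-V^0,\qquad
g_2=\partial_t\varphi^0+\tfrac12|\nabla\varphi^0|^2+H^0-c(t)
-g_1\partial_n\varphi^0 .$$
The functions $g_1$, $g_2$ and $\Delta\varphi^0$ vanish for $r\ge C\rho$. We
claim that
\begin{equation}\label{g12}
g_1\in S\Big(\frac\ell t\log\frac{2C\rho}r+\frac\ell r\Big),\qquad
g_2\in S\Big(\frac{\ell^2}{r^2}+\frac\ell{\rho^2}\Big),\qquad
\Delta\varphi^0\in S\Big(\frac{\ell^2}{r^3}\Big).
\end{equation}

For $r\le10\ell$, the surface is a catenoid up to a perturbation in
$S(\ell^2)$, so that $H^0\in S(1)$. The claim then follows from
(\ref{symbols}).

For $r\ge10\ell$ we compare with the exact solution $(\bar\Omega,\bar\Phi)$. By
the choice of $\ell$,
$$f^0-f=\chi(|y|/\rho)\big(\ell\log(|y|/\rho)+O(\ell^3/r^2)\big).$$
This function is in $S(\ell\log(2C\rho/r))$ and its gradient is in
$S(\ell/r)$, which gives the bound for $g_1$. For $|y|\le\rho$, $f^0$ is the
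sum of a minimal graph with slope $O(\ell/r)$ and of $f-d$, which has slope
$O(r)$. The mean curvature operator has no quadratic part, so the cross terms
are $O(\ell^2/r^2+\ell)$. For $\rho\le|y|\le2\rho$ the mean curvature changes
by $O(\ell/\rho^2)$. The other contributions to $g_2$ are
$O(|f^0-f|+g_1^2+|g_1V^0|)$, and they obey the same bound. Lastly,
$\Delta\bar\Phi$ vanishes to infinite order on $\bar\Omega$, and $\Omega^0$
extends beyond $\bar\Omega$ by $O(d)$. This proves (\ref{g12}).

We cut $g_2$ at $r=\ell^{1/2}\rho$ into an inner part in $S(\ell^2/r^2)$ and an
outer part $g_3\in S(\ell/\rho^2)$. We set $R=(0,-\chi(\varsigma)g_3)$ and let
$\cR$ be the rest. As $t=\rho^{3/2}$, the symbol bounds follow from
(\ref{g12}). The $L^2(\mu)$ norm of $\ell(r\rho)^{-1/2}$ over $\{r\le a\}$ is
$O(\ell(a/\rho)^{1/2})$. The part of the density which multiplies $\eta/r$ is
in $S(\ell^2/r)$, so that the logarithm in (\ref{annulus}) is harmless. Together
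with (\ref{sobolev}), this gives (\ref{resnorm}).
\end{proof}

\section{Estimates for the linearized operator}\label{sec_linear}

We call $u$ {\it admissible} if $|Du|\le\delta_0(\ell/r)^{1/2}$, where
$\delta_0$ is a small constant. In this section $L$ denotes $\cH''(u)$ for an
admissible $u$, or an average of such forms. By Lemma \ref{structure},
\begin{equation}\label{perturb}
\|(L-\cH''(0))v\|_*\lesssim\delta_0\|v\|_\loc .
\end{equation}
By (\ref{hessian}) and (\ref{sobolev}), $L$ is bounded on $X$ uniformly in $t$.

\subsection{The catenoid}
To {\it blow up} the neck, we dilate space by $1/\ell$, leave $\eta$ unchanged
and multiply $\varphi$ by $\ell^{1/2}$. As $t\to0$, $\Gamma^0$ converges
smoothly on compact sets to the catenoid $\cC$, and $\Omega^0$ to the side of
$\cC$ which contains the axis. Let $X_\infty$ be the completion of the smooth,
even, compactly supported pairs in the norm whose square is
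$\int|\nabla\varphi|^2+\int_\cC(|\nabla\eta|^2+r^{-4}\eta^2)$. The limit of
(\ref{hessian}) is
$$L_\infty[v,v]=\int|\nabla\varphi|^2+Q(\eta),\qquad
Q(\eta)=\int_\cC\big(|\nabla\eta|^2-|A|^2\eta^2\big).$$

The Gauss map is a conformal diffeomorphism from $\cC$ onto the sphere minus
two points, and it commutes with $x\mapsto-x$. Points have zero capacity, and
$|A|^2$ is comparable to $r^{-4}$. Hence the $\eta$-components of $X_\infty$ are
exactly the even functions in $H^1(S^2)$, and
$$Q(\eta)=\int_{S^2}\big(|\nabla\eta|^2-2\eta^2\big).$$
In particular, by (\ref{sobolev}), a sequence which is bounded in $X$ as
$t\to0$ has a subsequence whose blow-ups converge locally weakly to an element
of $X_\infty$.

On even functions, the eigenvalues of $-\Delta_{S^2}$ are $0,6,20,\dots$
Therefore $L_\infty$ {\it is an isomorphism from $X_\infty$ onto its dual, and
it has exactly one negative direction}. We fix an even function
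$\varphi_*\in C_c^\infty(\R^3)$ such that the functional
$\int_\cC\varphi_*\eta$ is close to $\int_{S^2}\eta$. Then
$Q(\eta)+C_0(\int_\cC\varphi_*\eta)^2$ is coercive for a universal $C_0$. On $X$
we define
\begin{equation}\label{functional}
\fl(v)=\ell^{-2}\int_{\Gamma^0}\varphi_*(x/\ell)\,\eta\,dS
=\ell^{-3/2}\omega(v,v_*),\qquad v_*=\big(0,\ell^{-1/2}\varphi_*(x/\ell)\big).
\end{equation}
Note that $|\fl(v)|\lesssim\|v\|_\loc$.

\begin{lemma}[Coercivity]\label{coercive}
If $r_0$, $\delta_0$ and $T$ are small, then there are finitely many smooth
pairs $v^i$, independent of $t$ and supported away from the origin, such that
the form
$$\tL[v,v']=L[v,v']+\sum_i\omega(v,v^i)\,\omega(v',v^i)$$
satisfies $\tL[v,v]+C_0\fl(v)^2\ge c_0\|v\|^2$ with a universal $c_0>0$.
\end{lemma}

\begin{proof}
We have $|A|^2\lesssim\ell^2r^{-4}+1$, and
$\int_{r\ge a\ell}\ell^2r^{-4}\eta^2\lesssim a^{-1}\|v\|^2$ by (\ref{annulus}).
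Along a blow-up sequence, the terms without derivatives converge on compact
sets, and the Dirichlet integral is lower semicontinuous. The coercivity on
$\cC$ thus gives a universal $c_1\in(0,1)$ such that
$$\int_{\Gamma^0}\big(|\nabla\eta|^2-|A|^2\eta^2\big)+C_0\fl(v)^2
\ge c_1\int_{\Gamma^0}\big(|\nabla\eta|^2+\ell^2r^{-4}\eta^2\big)
-C\|\eta\|_{L^2}^2-o(1)\|v\|^2 .$$

We fix $r_0$ so that the gradient part of $B$ is at most
$\frac{c_1}8\|v\|^2$. For any $\delta>0$, the rest of $B$ is bounded by
$\delta\|v\|^2+C_\delta\int(r^{-3/2}\eta^2+r^{-1/2}\psi^2)\,dS$. By
(\ref{sobolev}) and H\"older's inequality, a small neighborhood of the origin
contributes an arbitrarily small multiple of $\|v\|^2$ to the last integral.
Outside this neighborhood the reference flow is smooth up to $t=0$, and the map
$v\mapsto(\eta,\psi)\in L^2\times L^2$ is compact. It is therefore approximated
in norm by maps of finite rank built from functionals $\omega(\cdot,v^i)$. We
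can thus choose the $v^i$ so that all the lower-order terms, including
$C(\|\eta\|_{L^2}^2+\|\psi\|_{L^2}^2)$, add up to at most
$\frac{c_1}8\|v\|^2+\sum_i\omega(v,v^i)^2$. Finally we use (\ref{perturb}), and
take $c_0=c_1/2$.
\end{proof}

\begin{lemma}[Static response of the neck]\label{neck}
If $\delta_0$ is small, then
$$\|v\|_\loc\le C\|Lv\|_\flat+o(1)\|v\|\qquad\text{for all }v\in X .$$
\end{lemma}

\begin{proof}
By (\ref{perturb}) it suffices to consider $L=\cH''(0)$. If the estimate fails
for a given $C$, then there are $\delta>0$, times $t_j\to0$ and pairs $v_j$ with
$$\|v_j\|_\loc=1,\qquad\|Lv_j\|_\flat\le1/C,\qquad\|v_j\|\le1/\delta .$$
Let $v\in X_\infty$ be a weak limit of the blow-ups. Then $L_\infty v$ has norm
at most $1/C$, so that $v$ has norm $O(1/C)$.

Let $\chi_a=\chi(r/a\ell)$. We subtract the equations for $v_j$ and $v$, and
test with $\chi_a^2(v_j-v)$. The lower-order terms tend to zero by local
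compactness. Hence the Dirichlet norms of $\chi_a(v_j-v)$ have upper limit at
most $2/C$. With (\ref{tail}) we conclude that
$$1=\limsup_j\|v_j\|_\loc^2\le C'C^{-2}+C'a^{-1/4}\delta^{-2},$$
where $C'$ is independent of $a$, $\delta$ and $C$. If $C^2>C'$, we obtain a
contradiction by letting $a\to\infty$.
\end{proof}

\begin{lemma}[Time derivative of $L$]\label{rate}
Suppose that $|Du|+t|Du_t|=o(1)(\ell/r)^{1/2}$, and let $L=\cH''(u(t))$. Then
$|L_t[v,v]|\le C_1\,m\,t^{-1}\|v\|^2$ with a universal $C_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{structure} and (\ref{annulus}), $u$ and $B$ contribute
$o(1)\|v\|^2$ to $tL_t$. By (\ref{tail}), the region $r\ge a\ell$ contributes at
most $(Ca^{-1/4}+o(1))\|v\|^2$. On $r\le a\ell$ we blow up. By (\ref{ell}),
$tV^0/\ell$ converges smoothly to $m\,x\cdot n$ on $\cC$. Hence the coefficients
of $tL_t$ converge to $m$ times coefficients which depend only on the catenoid,
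and which are $O(r^{-1/2})$. These define a form with a universal bound. We
choose first $a$ large and then $T$ small.
\end{proof}

\subsection{Scale-invariant elliptic estimates}
A {\it patch} $P$ is either the part of the collar above a geodesic disc of
$\Gamma^0$ of radius $cr$, or a ball of radius $cr$ whose double is contained in
$\Omega^0$. The enlarged patch is denoted by $2P$. We write $\|\cdot\|_{n,P}$ for
the sum of the $H^n$ norms on $P$ and on $P\cap\Gamma^0$, computed after a
dilation by $1/r$.

\begin{lemma}\label{elliptic}
Let $n\ge1$, and suppose that $\|Du\|_{\max(n,3),2P}\lesssim1$. If
$Lv-\omega(Y,\cdot)$ has density $g$, then
$$\|Dv\|_{n,P}\lesssim\|Dv\|_{0,2P}+\|g\|_{n,2P}+r^{3/2}\|DY\|_{n-1,2P}.$$
\end{lemma}

\begin{proof}
After the dilation, $L$ is a variational system with coefficients bounded in
$H^{\max(n,3)}$. By Lemma \ref{structure}, its principal part is a small
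perturbation of $\int|\nabla\varphi|^2+\int|\nabla\eta|^2$. The term
$\omega(Y,\cdot)$ contributes $r^{3/2}$ times Neumann data in $H^n$ for
$\varphi$, and $r^{3/2}$ times a source in $H^{n-1}$ for $\eta$. Difference
quotients in $x'$ at fixed $\varsigma$ give the tangential derivatives of both
components. The interior equation then gives the remaining derivatives of
$\varphi$.
\end{proof}

We shall use the norms
$$\|v\|_{(n)}=\sup_P\|Dv\|_{n,P},\qquad
[v]_n=\sup_P\frac{\|Dv\|_{n,P}}{\Lambda_n},\qquad
\Lambda_n=\frac\ell r\log\frac{2r}\ell\,\Big(1+\frac{r^{3/2}}t\Big)^n .$$
The first is equivalent to the norm of $H^{n+1}\times H^{n+1}$, up to powers of
$\ell$ which depend only on $n$. Since $m\ge4K$, we have
$\Lambda_n\lesssim(\ell/r)^{1/2}$ for $n\le K$. Hence
$|Dv|\lesssim[v]_2(\ell/r)^{1/2}$. By (\ref{annulus}),
$$r\|Dv\|_{0,P}\lesssim
\min\big((r/\ell)^{1/4}\|v\|_\loc,\ \log^{1/2}(2r/\ell)\|v\|\big),$$
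and consequently
\begin{equation}\label{base}
\|v\|=O(\ell)\ \text{ and }\ \|v\|_\loc=o(\ell)\quad\Longrightarrow\quad
[v]_0=o(1).
\end{equation}
Note also that $\ell(r\rho)^{-1/2}=o(\Lambda_0)$ for $r\le C\rho$.

\begin{lemma}[Embeddedness]\label{embedded}
If $[u]_2=o(1)$, then $\Psi$ is an embedding for small $t$.
\end{lemma}

\begin{proof}
The map $\Psi$ is $C^1$-close to the identity on each dilated patch. So the
only possible self-intersection is between the two sheets near the origin, in
the region $|y|\ge4\ell$. There,
$$f^0\gtrsim\ell\log(2r/\ell)+r^2\gtrsim r\Lambda_2,\qquad
|\hat\eta|=o(r\Lambda_2).$$
Hence one sheet stays in $\{z>0\}$ and the other in $\{z<0\}$.
\end{proof}

\section{The smoothed problem}\label{sec_smooth}

We set $\ep=\ell$ and $h=\ell^{1/3}$. Fix $\kappa\in C_c^\infty(0,1)$ with
$\int\kappa=1$ and with vanishing moments of orders $1,\dots,K$, and define
$$\Pi g(t)=\int_0^1\kappa(\theta)\,g\big(t-\theta h(t)\big)\,d\theta .$$
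Let $0<\tau<T$. In this section and the next, we multiply $R$ and $\cR$ by
$1-\chi(t/\tau)$ without changing the notation. The bounds of Lemma
\ref{residual} hold uniformly in $\tau$. With $G(u)=\cH'(u)-\cH'(0)+\cR$, the
{\it smoothed problem} for the unknowns $u$ and $Y$ is
\begin{subequations}\label{smooth}
\begin{align}
G(u)&=\omega(Y,\cdot),\label{smooth.a}\\
Y+\ep Y_t&=u_t-R+q,\qquad q=\ep\,\Pi(u_{tt}-R_t),\label{smooth.b}\\
u=Y&=0\qquad\text{for }t\le\tau .
\end{align}
\end{subequations}
If $\Pi$ were the identity, we would have $Y=u_t-R$, and (\ref{smooth.a}) would
be (\ref{ham}) for $t\ge2\tau$.

We study solutions which satisfy
\begin{subequations}\label{boot}
\begin{alignat}{2}
\|u_k\|+\ep\|Y_k\|&\le M\ell t^{-k}\qquad&&(k\le K),\label{boot.a}\\
[u_k]_n&\le\delta_1t^{-k}&&(k+n\le K).\label{boot.b}
\end{alignat}
\end{subequations}
Here $M$ is large, and $\delta_1$ is so small that $u$ is admissible.

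\begin{lemma}\label{local}
Problem (\ref{smooth}) has a solution which is smooth in time with values in
$H^{K+1}\times H^{K+1}$. It can be continued as long as (\ref{boot}) holds.
\end{lemma}

\begin{proof}
Let $W=u-\ep Y$, so that (\ref{smooth.a}) reads
$G(u)=\ep^{-1}\omega(u-W,\cdot)$. The linearization in $u$ is
$L-\ep^{-1}\omega$. By Lemma \ref{coercive} and the Lax--Milgram lemma, it is
Fredholm of index zero. If $v$ is in its kernel, then $L[v,v]=0$ and
$\omega(v,v^i)=\ep L[v,v^i]=o(\|v\|)$. Also $\fl(v)=o(\|v\|)$, by (\ref{flat})
and Lemma \ref{neck}. Lemma \ref{coercive} then gives $v=0$. By Lemma
\ref{elliptic}, the linearization is an isomorphism from
$H^{K+1}\times H^{K+1}$ onto the functionals with density in $H^K$.

The implicit function theorem now expresses $u$, locally, as a smooth function
of $(t,W)$. Equation (\ref{smooth.b}) becomes
$$W_t=(1-\ep')\ep^{-1}(u-W)+R-q .$$
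After an integration by parts, $q$ depends on the past values of $u$ through a
smooth kernel. This is an ordinary differential equation with memory in a
Banach space, and it is solved by Picard iteration. Suppose that (\ref{boot})
holds up to a time $t^*$. Then $W$ converges in $H^{K+1}\times H^{K+1}$ as
$t\to t^*$, while $u$ is bounded in this space and converges in weaker norms.
The limit is admissible, and we can restart the argument at $t^*$.
\end{proof}

We record two elementary facts, in which $|\cdot|$ stands for $\|\cdot\|$ or
$[\,\cdot\,]_n$. First, two integrations by parts in $\theta$ cost $h^{-2}$,
and $\ep h^{-2}=\ell^{1/3}$. Hence
\begin{equation}\label{filter}
|q_k(t)|\lesssim\ell^{1/3}\sum_{j\le k}t^{j-k}
\sup_{[t/2,t]}\big(|u_j|+t|R_j|\big).
\end{equation}
Second, suppose that $g+\ep g_t=F$ and that $g=0$ for $t\le\tau$. Let $b$ be a
weight with $b(t')\lesssim(t/t')^Cb(t)$ for $t'\le t$. Then
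\begin{equation}\label{duhamel}
|F_j|\le b\,t^{-j}\ \ (j\le k)\quad\Longrightarrow\quad
|g_j|\lesssim b\,t^{-j}\ \ (j\le k).
\end{equation}
This follows from Duhamel's formula and induction on $j$. Indeed, by
(\ref{slowly}) the norms at times $t'\le t$ are comparable up to a factor
$C(t/t')^C$, and the kernel $\exp(-\int_{t'}^t\ep^{-1})$ absorbs such factors.

\section{$\tau$-independent estimates and an approximate solution}
\label{sec_apriori}

\begin{proposition}\label{approx}
There exist $T>0$ and pairs $u$, $Z$ on $(0,T]$ such that
\begin{equation}\label{approxeq}
\cH'(u)=\omega(u_t+Z,\cdot),
\end{equation}
with $\|u\|\lesssim\ell$ and
$$[u_k]_n=o(t^{-k})\quad(k+n\le K),\qquad
\|Z_k\|_{(n)}\lesssim\ell^{(K-k-n-3)/3}\quad(k+n\le K-3).$$
\end{proposition}

\begin{proof}
We assume (\ref{boot}) and improve it. Let $a_k=\ell t^{-k}$. In this proof the
constants $C$ do not depend on $M$, whereas the quantities $o(1)$ may. By
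(\ref{filter}) and (\ref{duhamel}),
\begin{equation}\label{Ylow}
\|Y_k\|\lesssim Ma_{k+1}\qquad(k\le K-1).
\end{equation}

\noindent{\bf Step 1. Smallness at the neck.}
For $1\le k\le K+1$ and $L=\cH''(u)$, we differentiate (\ref{smooth.a}) to get
\begin{equation}\label{Gk}
G_k:=Lu_k+\Sigma_k+\cR_k=\omega(Y_k,\cdot).
\end{equation}
For $k=0$ the same equation holds with $L=\int_0^1\cH''(\theta u)\,d\theta$ and
$\Sigma_0=0$. The functional $\Sigma_k$ is the sum of
$(\partial_t^k\cH')(u)-(\partial_t^k\cH')(0)$ and of terms
$$(\partial_t^j\cH^{(p+1)})(u)[u_{i_1},\dots,u_{i_p},\cdot\,],\qquad
j+i_1+\dots+i_p=k,\quad1\le i_1,\dots,i_p<k .$$
Each term has either an explicit time derivative or at least two factors
$u_i$. All factors but one have $i\le k/2\le K-2$, and they satisfy
$|Du_i|\lesssim t^{-i}\fm$. Each term therefore contains the weight $\fm$, and
\begin{equation}\label{Sigma}
\|\Sigma_k\|_*\lesssim\sum_{i<k}t^{i-k}\|u_i\|_\loc,\qquad
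\|L_tv\|_*\lesssim t^{-1}\|v\|_\loc .
\end{equation}
We apply Lemma \ref{neck} to (\ref{Gk}), and use (\ref{flat}), (\ref{resnorm})
and (\ref{boot.a}). Induction on $k$ yields
\begin{equation}\label{locsmall}
\|u_k\|_\loc=o(a_k)\quad(k\le K),\qquad
\|\Sigma_k\|_*=o(a_k)\quad(k\le K+1).
\end{equation}

\noindent{\bf Step 2. Space derivatives.}
We claim that $[u_k]_n=o(t^{-k})$ for $k+n\le K$. For $n=0$ this is
(\ref{base}). Suppose that it holds for $n-1$. Lemma \ref{residual},
(\ref{filter}) and (\ref{duhamel}) give $[Y_k]_{n-1}=o(t^{-k-1})$ for
$k+n\le K$. By (\ref{boot.b}) and the product estimate
$H^n\cdot H^{\max(n,2)}\subset H^n$, the density of $\Sigma_k$ is bounded in
$\|\cdot\|_{n,P}$ by $C\sum_{i<k}t^{i-k}\|Du_i\|_{n,P}$. That of $\cR_k$ is
$o(t^{-k}\Lambda_0)$. Since $r^{3/2}t^{-1}\Lambda_{n-1}\le\Lambda_n$, the claim
for $n$ follows from Lemma \ref{elliptic} by induction on $k$. This improves
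(\ref{boot.b}).

\smallskip
\noindent{\bf Step 3. Energy estimates for the time-differentiated problems.}
Let $1\le k\le K$. Differentiating (\ref{smooth.b}), we obtain
\begin{equation}\label{Yk}
Y_k+\ep Y_{k+1}=u_{k+1}+F,\qquad
F=q_k-R_k-\sum_{j=1}^k\binom kj\ep^{(j)}Y_{k+1-j}.
\end{equation}
By (\ref{resnorm}), (\ref{filter}) and (\ref{Ylow}),
$\|F\|\lesssim t^{-1}(a_k+\ep\|Y_k\|)$. By (\ref{Gk}),
\begin{equation}\label{GG}
G_k+\ep G_{k+1}=\omega(u_{k+1}+F,\cdot).
\end{equation}
Since $\omega$ is antisymmetric, testing with $u_{k+1}+F$ gives
\begin{equation}\label{identity}
G_k[u_{k+1}]+\ep G_{k+1}[u_{k+1}]=-(G_k+\ep G_{k+1})[F].
\end{equation}
We write $S_k=\Sigma_k+\cR_k$ and
$\mathcal D=\ep(\|u_{k+1}\|^2+\|Y_k\|^2)$. We call a quantity
{\it acceptable} if it is bounded by $CMa_k^2/t+o(1)\mathcal D$. Note that
$\ep/t^2=o(1)$, and that
$$\|S_k\|_*+t\|S_{k+1}\|_*\lesssim a_k,\qquad
\|G_k+\ep G_{k+1}\|_*\lesssim Ma_k+\ep\|u_{k+1}\| .$$
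Hence the right-hand side of (\ref{identity}) is acceptable. By (\ref{GG}), so
are $\omega(u_k,v^i)\omega(u_{k+1},v^i)$ and $\ep\,\omega(u_{k+1},v^i)^2$. We
may therefore replace $L$ by $\tL$ in what follows.

The first term of (\ref{identity}) is
$$\frac d{dt}\Big(\frac12L[u_k,u_k]+S_k[u_k]\Big)
+\frac12L_t[u_k,u_k]-S_{k+1}[u_k].$$
The last two terms are acceptable by (\ref{Sigma}) and (\ref{locsmall}).

For the second term, Lemma \ref{neck}, (\ref{flat}) and (\ref{Yk}) give
$$|\fl(u_{k+1})|\lesssim a_k/t+o(1)\big(\|u_{k+1}\|+\|Y_k\|\big).$$
Thus $\ep\,\fl(u_{k+1})^2$ is acceptable. By Lemma \ref{coercive}, the second
term is at least $c_0\ep\|u_{k+1}\|^2$, up to acceptable terms.

Finally, we take the inner product of (\ref{Yk}) with $\ep Y_k$ in $X$. Up to
acceptable terms, this gives
$$\frac d{dt}\big(\ep^2\|Y_k\|^2\big)+\ep\|Y_k\|^2\le\ep\|u_{k+1}\|^2 .$$
It follows that the energy
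$$\mathcal E_k=\tfrac12\tL[u_k,u_k]+S_k[u_k]+\tfrac12c_0\,\ep^2\|Y_k\|^2$$
satisfies $\mathcal E_k'+\frac14c_0\mathcal D\le CMa_k^2/t$. It vanishes at
$t=\tau$, and $\int_0^ta_k^2\,dt'/t'\lesssim a_k^2$ because $m>K$. By Lemma
\ref{coercive} and (\ref{locsmall}),
$$\|u_k\|+\ep\|Y_k\|\le CM^{1/2}a_k\qquad(1\le k\le K).$$

For $k=0$, (\ref{slowly}) gives
$\frac d{dt}\|u\|^2\le2\|u\|\|u_1\|+Ct^{-1}\|u\|_\loc^2$. Hence
$\|u\|\le CM^{3/4}\ell$, while $\ep\|Y\|=o(\ell)$ by (\ref{Ylow}). Choosing $M$
large and then $T$ small, we improve (\ref{boot.a}). By Lemma \ref{local}, the
solution exists on $(0,T]$, with $T$ and all bounds independent of $\tau$.

\smallskip
\noindent{\bf Step 4. Consistency.}
The pair $Z=Y-u_t+R$ solves
$$Z+\ep Z_t=-\ep\,(1-\Pi)(u_{tt}-R_t).$$
Let $p=K-k-n-2\ge1$. We apply Taylor's formula of order $p$ with integral
remainder, and use the vanishing moments of $\kappa$. By Step 2, the $j$-th time
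derivative of the right-hand side is $O(h^pt^{-j-p-2})$ in $[\,\cdot\,]_n$ for
$j\le k$. By (\ref{duhamel}),
$[Z_k]_n\lesssim h^pt^{-K}\lesssim\ell^{(p-1)/3}$. Equation (\ref{approxeq})
holds for $t\ge2\tau$. We conclude by letting $\tau\to0$ along a subsequence,
using the Arzel\`a--Ascoli theorem on compact subsets of $(0,T]$.
\end{proof}

\section{The unstable mode of the neck}\label{sec_mode}

From now on $u$ is given by Proposition \ref{approx}, and $L=\cH''(u)$.

\begin{lemma}\label{mode}
There are $C^1$ functions $\lambda(t)$ and $e_\pm(t)\in X$ such that
$$\tL e_\pm=\pm\lambda\,\omega(e_\pm,\cdot),\qquad
\ell^{-1}\le\lambda\lesssim\ell^{-3/2},\qquad
\|e_\pm\|+t\|\partial_te_\pm\|\lesssim1,$$
and $\tL[e_+,e_-]\le-c$. The coordinates
$\alpha_\pm(w)=\tL[w,e_\mp]/\tL[e_+,e_-]$ satisfy
\begin{equation}\label{cone}
c_2\|w\|^2\le\tL[w,w]+C_2\big(\alpha_+(w)^2+\alpha_-(w)^2\big)
\end{equation}
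with universal $c_2,C_2>0$. For $n\le K$, $\|e_\pm\|_{(n)}\lesssim\ell^{-p}$,
where $p$ depends only on $n$.
\end{lemma}

\begin{proof}
{\bf Step 1. Existence.}
By Lemma \ref{coercive}, $|v|_L^2=\tL[v,v]+C_0\fl(v)^2$ defines an equivalent
norm on $X$. We pick a smooth, even, compactly supported $\eta$ on $\cC$ with
$Q(\eta)<0$, and transplant it to the neck. This gives a pair $v^0$ with
$\fl(v^0)=1$ and $\tL[v^0,v^0]\le-c$. Blowing up the neck, we see that
$$|v^0|_L+|v_*|_L\le C,\qquad
|\fl(v)|+\ell^{-3/2}|\omega(v,v^0)|\le C\|v\| .$$
These constants, and all the constants in Steps 1 and 2, are universal.

The form $\tL$ is coercive on $\ker\fl$. For each real $\lambda$, the
Lax--Milgram lemma gives a unique $e_\lambda$ and a number $\gamma(\lambda)$
such that
$$\fl(e_\lambda)=1,\qquad
\tL e_\lambda-\lambda\,\omega(e_\lambda,\cdot)=\gamma(\lambda)\,\fl .$$
Testing with $e_\lambda$ and $e_{-\lambda}$, and differentiating in $\lambda$,
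we find that
$$\gamma(\lambda)=\tL[e_\lambda,e_\lambda]=\gamma(-\lambda),\qquad
\gamma'(\lambda)=-\omega(e_\lambda,e_{-\lambda}).$$
Since $e_0$ minimizes $\tL$ on $\{\fl=1\}$, we have $\gamma(0)<0$. If
$\gamma(\lambda)\le0$, then $|e_\lambda|_L^2\le C_0$. Testing with $v_*$ and
using (\ref{functional}), we then get $|\lambda|\ell^{3/2}\le C$. Hence $\gamma$
has a zero $\lambda\in(0,C\ell^{-3/2}]$, and we set $e_\pm=e_{\pm\lambda}$.

\smallskip
\noindent{\bf Step 2. Nondegeneracy.}
We have $\tL[e_\pm,e_\pm]=0$ and $e_\pm-v^0\in\ker\fl$. Hence
$2\tL[e_\pm,v^0]\le\tL[v^0,v^0]\le-c$, and therefore
$\lambda\,\omega(e_+-e_-,v^0)\le-c$. It follows that $|e_+-e_-|_L\ge c$, and
$$\tL[e_+,e_-]=-\tfrac12|e_+-e_-|_L^2\le-c .$$
Write $w=\alpha_+e_++\alpha_-e_-+w^\perp$, and let $e=\frac12(e_++e_-)$. The
vector $w^\perp$ is $\tL$-orthogonal to $e_\pm$, and
$w^\perp-\fl(w^\perp)e\in\ker\fl$. Thus
$$\tL[w^\perp,w^\perp]=|w^\perp-\fl(w^\perp)e|_L^2-\fl(w^\perp)^2\,\tL[e,e]
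\ge c|w^\perp|_L^2,$$
and (\ref{cone}) follows.

\smallskip
\noindent{\bf Step 3. The remaining bounds.}
The eigenvalue equation can be written as
$$Le_\pm=\omega\Big(\pm\lambda e_\pm+\sum_i\omega(e_\pm,v^i)v^i,\ \cdot\Big).$$
Lemma \ref{elliptic} gives the bounds on $\|e_\pm\|_{(n)}$. If
$\lambda\le\ell^{-1}$, then (\ref{flat}) and Lemma \ref{neck} give
$1=\fl(e_+)=o(1)$, which is absurd.

At each positive zero, $\gamma'=-\tL[e_+,e_-]/\lambda>0$. So this zero is unique
and simple, and $\lambda$ and $e_\pm$ are $C^1$ in $t$. Differentiating in $t$,
$$\tL\partial_te_+-\lambda\,\omega(\partial_te_+,\cdot)
=-L_te_++(\lambda'/\lambda)\tL e_+ .$$
The left-hand side vanishes on $e_-$, so that $|\lambda'/\lambda|\lesssim1/t$.
Differentiating $\fl(e_+)=1$ gives $\fl(\partial_te_+)=O(1/t)$. The vector
$\partial_te_+-\fl(\partial_te_+)e_+$ lies in $\ker\fl$ and solves the same
equation as $\partial_te_+$. Testing with it yields
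$\|\partial_te_+\|\lesssim1/t$. The argument for $e_-$ is the same.
\end{proof}

\section{Energy estimates for the exact problem}\label{sec_exact}

Let $k_*=s+8$. The integer $N$ will be chosen below in terms of $k_*$ alone. We
then take $K=3k_*+6N+6$, so that
\begin{equation}\label{Zsmall}
\|Z_k\|_{(n)}\lesssim\ell^{2N}\qquad(k+n\le3k_*).
\end{equation}
In this section $p$ denotes exponents which may change from line to line, but
which depend only on $k_*$. In particular, they do not depend on $N$.

The pair $U=u+w$ solves (\ref{ham}) if and only if
\begin{equation}\label{weq}
\omega(w_t-Z,\cdot)=\cH'(u+w)-\cH'(u).
\end{equation}
Let $0<\tau<T$ and $|\vartheta|\le2$. As data at time $\tau$ we take the boundary
values $(\eta,\psi)$ of $u+\vartheta\ell^Ne_+$. We smooth them, linearly in
$\vartheta$ and preserving the symmetry, with an error $O(\ell^{2N})$ in
$H^{3k_*}$. By Lemma \ref{embedded} the domain is embedded. Proposition
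\ref{lwp} provides a smooth solution, which is symmetric by uniqueness.

By (\ref{approxeq}), the potential of $u$ is harmonic, and $e_+$ solves the
linearized Laplace equation. Remark \ref{cauchy} and (\ref{Zsmall}) therefore
show that at $t=\tau$,
\begin{equation}\label{initial}
\|w-\vartheta\ell^Ne_+\|\lesssim\ell^{2N-p},\qquad
\|w_k\|_{(n)}\lesssim\ell^{N-p}\quad(k+n\le k_*).
\end{equation}

\begin{proposition}\label{trap}
Let $N$ be sufficiently large, and suppose that $|\alpha_+(w)|\le\ell^N$ at
$t=\tau$. As long as $t\le T$ and $|\alpha_+(w)|\le\ell^N$, the solution exists,
is embedded, and satisfies
\begin{equation}\label{wbound}
\|w_k\|_{(n)}\lesssim\ell^{N-p}\qquad(k+n\le k_*).
\end{equation}
If $|\alpha_+(w)|=\ell^N$, then $\ell^{-N}|\alpha_+(w)|$ has a positive
derivative. Neither $T$ nor the constants depend on $\tau$.
\end{proposition}

\begin{proof}
We make the bootstrap assumptions
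\begin{equation}\label{boot2}
|\alpha_-(w)|\le\ell^N,\qquad\tL[w,w]\le\ell^{2N},\qquad
\|w_k\|_{(n)}\le\ell^{3N/4}\quad(k+n\le k_*).
\end{equation}
By (\ref{initial}) they hold strictly at $t=\tau$. They imply that $U$
satisfies the hypotheses of Lemmas \ref{rate} and \ref{embedded}. By
(\ref{cone}), they also imply that $\|w\|\le C_3\ell^N$ with a universal $C_3$.

\smallskip
\noindent{\bf Step 1. The basic energy law.}
Equation (\ref{weq}) reads $\omega(w_t,\cdot)=Lw+\mathcal N$, with
$\|\mathcal N\|_*\lesssim\ell^{3N/2-p}$. Testing with $w_t$, we get
$L[w,w_t]=O(\ell^{9N/4-p})$. Also $|\omega(w_t,v^i)|\lesssim\ell^N$. By Lemma
\ref{rate},
$$\frac d{dt}\tL[w,w]\le(C_1C_3^2+o(1))\,\frac mt\,\ell^{2N},
\qquad\text{while}\qquad
\frac d{dt}\ell^{2N}=(2N+o(1))\,\frac mt\,\ell^{2N}.$$
If $2N>C_1C_3^2$, the second inequality in (\ref{boot2}) remains strict.

\smallskip
\noindent{\bf Step 2. The stable and unstable coordinates.}
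By Lemma \ref{mode},
$$\tL[w_t,e_\mp]=\pm\lambda\,\omega(w_t,e_\mp)
=\pm\lambda\big(L[w,e_\mp]+\mathcal N[e_\mp]\big).$$
Since $\lambda\,\omega(e_\mp,v^i)=\mp\tL[e_\mp,v^i]=O(1)$, replacing $L$ by $\tL$
on the right costs $O(\|w\|)$. Hence
$$\frac d{dt}\alpha_\pm(w)=\pm\lambda\alpha_\pm(w)
+O\big(t^{-1}\ell^N+\lambda\|\mathcal N\|_*\big)
=\pm\lambda\alpha_\pm(w)+o(\lambda\ell^N).$$
We also have $(\ell^N)'=o(\lambda\ell^N)$. So the first inequality in
(\ref{boot2}) remains strict, and the assertion about $\alpha_+$ follows.

\smallskip
\noindent{\bf Step 3. The time-differentiated problems.}
We show by induction that $\|w_k\|\lesssim\ell^{N-p}$ for $k\le k_*$. Let
$k\ge1$ and $L^U=\cH''(U)$. Differentiating (\ref{weq}), we obtain
\begin{equation}\label{wk}
L^Uw_k+\mathcal S_k=\omega(w_{k+1}-Z_k,\cdot).
\end{equation}
Each term of $\mathcal S_k$ contains a factor $Dw_j$ with $j<k$. We estimate
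the highest such factor in $L^2$ and all other factors in $L^\infty$. Lemma
\ref{structure} and the induction hypothesis then give
$$\|\mathcal S_k\|_*\lesssim\ell^{N-p},\qquad
\|\partial_t\mathcal S_k-kL^U_tw_k\|_*\lesssim\|w_k\|+\ell^{N-p}.$$
The equation for $w_{k-1}$ gives $\|\omega(w_k,\cdot)\|_*\lesssim\ell^{N-p}$.
By (\ref{functional}), this controls $\fl(w_k)$ as well as the
$\omega(w_k,v^i)$. Thus, by Lemma \ref{coercive},
$$E_k:=\tfrac12L^U[w_k,w_k]+\mathcal S_k[w_k]
\ge\tfrac14c_0\|w_k\|^2-C\ell^{2N-p}.$$
Testing (\ref{wk}) with $w_{k+1}-Z_k$, and using Lemma \ref{rate}, we find that
$$E_k'=(k+\tfrac12)L^U_t[w_k,w_k]+O\big(\|w_k\|^2+\ell^{2N-p}\big)
\le\frac{4(k+1)C_1}{c_0}\,\frac{\ell'}\ell\,E_k+C\ell^{2N-p}.$$
If $2N-p>4(k_*+1)C_1/c_0$, then Gronwall's inequality and (\ref{initial}) give
$E_k\lesssim\ell^{2N-p}$. This completes the induction.

\smallskip
\noindent{\bf Step 4. Space derivatives.}
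We apply Lemma \ref{elliptic} to (\ref{wk}), and for $k=0$ to (\ref{weq}) with
the operator $\int_0^1\cH''(u+\theta w)\,d\theta$. Estimating products as in
Step 2 of Proposition \ref{approx}, we get
$$\|w_k\|_{(n)}\lesssim\ell^{-p}\Big(\|w_k\|+\sum_{j<k}\|w_j\|_{(n)}
+\|w_{k+1}-Z_k\|_{(n-1)}\Big).$$
Induction on $n$, and then on $k$, proves (\ref{wbound}). For $N>4p$ this
improves the last assumption in (\ref{boot2}). By Lemma \ref{embedded} and
Proposition \ref{lwp}, the solution can be continued.

All the conditions imposed on $N$ involve only $k_*$ and universal constants.
\end{proof}

\section{The limit as $\tau\to0$ and the proof of Theorem \ref{theorem1}}
\label{sec_limit}

Fix $\beta\in(-1,1)$ and $\tau$. By (\ref{initial}),
$\ell^{-N}\alpha_+(w)=\vartheta+o(1)$ at $t=\tau$. We restrict $\vartheta$ to an
interval on which this quantity lies in $[-1,1]$, and takes the values $-1$ and
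$1$ at the endpoints. We stop the solution when $|\alpha_+(w)|=\ell^N$ for the
first time, or at $T$ if this does not happen earlier. Let $\Theta(\vartheta)$
be the value of $\ell^{-N}\alpha_+(w)$ at the stopping time.

By Proposition \ref{trap} the exit is transversal, so that $\Theta$ is
continuous. It takes the values $\pm1$ at the endpoints, and hence it takes the
value $\beta$. As $|\beta|<1$, the corresponding solution exists on $[\tau,T]$
and satisfies (\ref{wbound}).

We let $\tau\to0$ along a subsequence. By the Arzel\`a--Ascoli theorem, we
obtain a solution $U_\beta=u+w_\beta$ of (\ref{ham}) on $(0,T]$, which satisfies
(\ref{wbound}) and
\begin{equation}\label{final}
\alpha_+(w_\beta)=\beta\,\ell^N\qquad\text{at }t=T .
\end{equation}
In particular, $\|U_\beta\|\lesssim\ell$, and
$[\partial_t^kU_\beta]_n=o(t^{-k})$ for $k+n\le k_*$.

Assertion (i) follows from the Sobolev embedding theorem and Lemma
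\ref{embedded}. Assertion (iii) holds because the weights $\Lambda_n$ are
bounded. The reference flow clearly has the convergence properties in (ii).
They pass to $U_\beta$, since $\|\nabla\varphi\|_{L^2}\lesssim\ell$ and
$\Psi-\operatorname{Id}\to0$ in $C^1$, and since $t^{-k}\Lambda_n\to0$ away from
the origin for $k+n\le K$.

For (iv), suppose that $\beta$ and $\beta'$ give the same state of the fluid at
some time. By uniqueness, the two flows agree on $(0,T]$. Both potentials
satisfy (\ref{potential}) with the same $c(t)$, so on each component they
differ by a constant which does not depend on time. This constant vanishes,
because $\|w_\beta-w_{\beta'}\|\to0$ as $t\to0$. By (\ref{final}),
$\beta=\beta'$. \qed

\section{Contact states of high order}\label{sec_density}

\subsection{Proof of Theorem \ref{theorem2}}
We now use fixed coordinates $(y,z)$, in which one sheet is $z=f(t,y)$, with
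$f(0,0)=0$ and $\nabla f(0,0)=0$. Since $d(t)=(1+o(1))f(t,0)$, the contact has
order $m$ when
\begin{equation}\label{jets}
\partial_t^jf(0,0)=0\quad(1\le j<m),\qquad\partial_t^mf(0,0)>0 .
\end{equation}

\noindent{\bf Step 1. The flat problem.}
For a half-space at rest, the linearized equations are
$\eta_t=|\nabla|\psi$ and $\psi_t=\Delta\eta$. Thus
$$\partial_t^{2i}\eta=(-1)^i|\nabla|^{3i}\eta,\qquad
\partial_t^{2i+1}\eta=(-1)^i|\nabla|^{3i+1}\psi .$$
The functionals $\partial_t^j\eta(0)$, $0\le j\le m$, and $\nabla\eta(0)$ of the
data $(\eta,\psi)$ have linearly independent Fourier symbols. We can therefore
choose $(\eta^i,\psi^i)\in C_c^\infty(\R^2)^2$, $1\le i\le m$, with
$\eta^i=O(|y|^2)$, such that the matrix
$\big(\partial_t^j\eta^i(0)\big)_{1\le i,j\le m}$ is the identity.

\smallskip
\noindent{\bf Step 2. A perturbation at a small scale.}
For small $\delta>0$ and small $b\in\R^m$, we perturb the given state on one
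sheet by
\begin{equation}\label{bump}
\sum_ib_i\big(\delta\,\eta^i(y/\delta),\ \delta^{1/2}\psi^i(y/\delta)\big),
\end{equation}
and symmetrically on the other sheet. We use the coordinates of Section
\ref{sec_ham}, with the unperturbed solution as the reference flow and with
$r\equiv\delta$. For the perturbed solution we set
$$J^\delta_j(b)=\delta^{3j/2-1}\,\partial_t^jf(0,0),\qquad1\le j\le m .$$
These are the time derivatives of the height in the variables $x/\delta$,
$t/\delta^{3/2}$, $\Phi/\delta^{1/2}$, in which (\ref{potential}) keeps its form.

In these variables the reference flow has uniformly bounded geometry and
velocity, and $\mathfrak X(t,0)=0$. By Remark \ref{cauchy}, $\mathfrak X$ is
smooth near zero, uniformly in $\delta$. The time derivatives at $t=0$ are
finite compositions of $\mathfrak X$ and its derivatives. Hence the maps
$J^\delta$ are bounded in $C^2$ on a fixed ball.

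As $\delta\to0$, the reference flow near either sheet converges smoothly on
compact sets to a half-space at rest. The distance between the two contact
points, measured inside the liquid, tends to infinity. The solutions of the
linearized Dirichlet problem converge in the energy norm, and hence in the
higher norms. This holds first for smooth compactly supported data, and then
for all data by the uniform bounds. Thus the linearization of $\mathfrak X$
converges strongly to the operator of Step 1, and its time derivatives converge
to zero. The exterior normal points downward, so that
$\partial_bJ^\delta(0)\to-I$.

\smallskip
\noindent{\bf Step 3. Conclusion.}
Since $d'(0)=0$, we have $J^\delta_1(0)=0$ and $J^\delta(0)=O(\delta^2)$. The
inverse function theorem provides $b=O(\delta^2)$ with
$J^\delta(b)=(0,\dots,0,\delta^2)$, which gives (\ref{jets}). The two components
of (\ref{bump}) are then $O(\delta)$ and $O(\delta^{1/2})$ in $C^2$. The first
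is also $O(\delta|y|^2)$, so the sheets still touch only at the origin, and with
positive curvatures. \qed

\subsection{Proof of Corollary \ref{cor}}
Two unit balls at rest which are tangent at the origin form a contact state.
Let $m\ge m_0$ be even. By Theorem \ref{theorem2}, there is a contact state of
order $m$ which consists of two strictly convex drops. For small $t\neq0$, the
two drops of $\bar\Omega(t)$ are strictly convex and have disjoint closures. We
take their state at a small negative time as initial data.

We follow $(\bar\Omega,\bar\Phi)$ up to $t=0$, and continue either with
$(\bar\Omega,\bar\Phi)$ or with any of the flows $(\Omega_\beta,\Phi_\beta)$ of
Theorem \ref{theorem1}. On each side of $t=0$, integration by parts gives
(\ref{weak}), up to boundary terms at $t=0$. These cancel by assertion (ii). The
energy is constant on each side of $t=0$, and by (ii) it is continuous there.
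The last part of (ii) shows that the solution is of class $C^s$ across $t=0$,
away from the origin. Two balls joined by a solid neck form a ball, and (a) is
proved.

Equations (\ref{euler}) and (\ref{weak}) are invariant under
$(t,\mathbf u)\mapsto(-t,-\mathbf u)$. Applying this symmetry to the merging
solutions proves (b). \qed

\end{document}
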